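\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ss}{\mathfrak{S}}
\newcommand{\II}{\mathfrak{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{defi}{Definition}

\title[$q$-Quasiadditive functions in total variation]{$q$-Quasiadditive Functions on Polynomial Values and Primes: A Limit Theorem in Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the distribution of an arbitrary $q$-quasiadditive function on the values of an arbitrary integer polynomial, at integers and at primes. It agrees in total variation with the distribution on a random integer whose inner digits are uniform. No growth or moment condition is needed, the estimate is uniform in the function, and its relative error is small for all events whose probability exceeds a small negative power of the range. As corollaries, the central limit theorem of Kropf and Wagner holds on these sequences with large deviations up to linear order, and a local limit theorem holds under a second moment condition.
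\end{abstract}

\maketitle

\section{Introduction}

The statistics of functions defined by base-$q$ digits have been studied for decades, both on all integers and on sparse sequences (see, e.g., \cite{Gel,BK,MRp}). Kropf and Wagner \cite{KW} observed that many such functions can be evaluated by cutting the expansion at long runs of zeros. Block counts and the weight of the nonadjacent form are examples. We use their notion with values in any abelian group.

\begin{defi}
A function $f$ on the nonnegative integers is \emph{$q$-quasiadditive} with parameter $r$ if $f(q^{l+r}a+b)=f(a)+f(b)$ for all $a,l\ge0$ and $0\le b<q^l$. It is \emph{$q$-quasimultiplicative} if the same holds with a product in place of the sum.
\end{defi}

The main theorem of \cite{KW} concerns a uniformly random integer $n<q^k$. If $f\not\equiv1$ is positive and $q$-quasimultiplicative with $|\log f(n)|=O(\log n)$, then $\log f(n)$ is asymptotically normal, with mean $\mu k+O(1)$ and variance $\sigma^2k+O(1)$.

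For $q$-additive functions, Bassily and K\'atai \cite{BK} proved a central limit theorem on polynomial values at integers and primes. Finer information is harder to obtain. Mauduit and Rivat determined the distribution of digit sums of primes \cite{MRp} and squares \cite{MRs} in residue classes. Their work on primes was extended to block counts \cite{Han} and automatic sequences \cite{Mul}. Local limit theorems on primes are known for the digit sum \cite{DMR}, for digit counts \cite{MMR}, and for digit sums in two bases \cite{MS}. In higher degree, there are results for binary cubes \cite{Sp3} and for large bases \cite{DMRp,DMuR}. M\"ullner and Shubin \cite{MS} mention a recent preprint that claims to solve Gelfond's problem on digit sums of polynomial values in full. We have not seen it, and claim no priority for that special case of our results.

We prove one estimate for all quasiadditive functions at once. Fix $P\in\Z[t]$ of degree $d\ge1$, and an integer $x_0\ge2$ such that $P,P',\dots,P^{(d)}$ are positive on $[x_0,\infty)$. For large $x$ and small $\eta>0$, let $k$ be minimal with $q^k>2P(x)$, and set
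\[
X=q^k,\quad j=\lfloor\eta k\rfloor,\quad R=q^j,\quad D=(q-1)R,\quad E=e^{-(\log x)^{1/5}}.
\]
We consider two settings, in each of which $\xi$ and $\zeta$ are independent.
\begin{itemize}
\item \emph{Integers.} $N$ is a uniform integer in $[x_0,x]$, $\xi$ is a uniform real number in $[x_0,x]$, and $\zeta$ is a uniform residue modulo $D$.
\item \emph{Primes.} $N$ is a uniform prime in $[x_0,x]$, $\xi\in[x_0,x]$ has density proportional to $1/\log t$, and $\zeta$ is a uniform reduced residue modulo $D$.
\end{itemize}
Let $Y$ be the least integer with $Y\ge P(\xi)$ and $Y\equiv P(\zeta)\pmod D$. It has essentially the leading digits, final digits and residue modulo $q-1$ of a polynomial value, but its inner digits are essentially uniform.

\begin{theorem}\label{main}
Fix $q\geq2$, $r$, $P$ and a sufficiently small $\eta>0$. There is $c>0$ such that, in both settings,
\[
\PP\bigl(f(P(N))\in S\bigr)=(1+O(E))\,\PP\bigl(f(Y)\in S\bigr)+O(x^{-c})
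\]
for every $q$-quasiadditive or $q$-quasimultiplicative function $f$ with parameter $r$ and every set $S$. The constants do not depend on $f$ or $S$. In particular, the total variation distance between $f(P(N))$ and $f(Y)$ is $O(E)$.
\end{theorem}

The term $x^{-c}$ cannot be dropped, and $c$ must tend to $0$ as $r\to\infty$. We do not claim that the rate $E$ is optimal.

Section~\ref{s2} collects elementary properties, and Section~\ref{s3} deals with small sets of digits of polynomial values. Section~\ref{s4} proves cancellation for quasimultiplicative functions. It combines Spiegelhofer's method of eliminating digit windows \cite{Sp1,Sp3} with sets that have many differences and few sums, which go back to Haight \cite{Hai} and Ruzsa \cite{Ruz}. Theorem~\ref{main} is proved in Section~\ref{s5}, where the treatment of major arcs is modelled on \cite{FM,Bou}. Finally, Section~\ref{s6} derives large deviation and local limit theorems.

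We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance to the nearest integer. Averages are denoted by $\E$, and $L^p$-norms are normalised. The positive constants $c,C$ may change from line to line. The weight $\lambda$ is $1$ in the first setting and von Mangoldt's function $\Lambda$ in the second.

\section{Elementary properties}\label{s2}

The parameter $r$ can be increased, so we assume $r\ge1$. Quasimultiplicative functions will have parameter $r$ and satisfy $F(0)=1$. We identify a word with the integer it represents and count positions from the right, starting at $0$.

As in \cite{KW}, let $\B$ be the set of positive integers not divisible by $q$ whose expansion avoids $0^r$. An \emph{atom} is the word $0$ or a word $m0^r$ with $m\in\B$. For every word $v$, the word $v0^r$ factors uniquely into atoms, which we call the atoms of $v$. After padding with zeros on the left, an atom ends exactly where an occurrence of $0^r$ ends.

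The \emph{census} of $n$ is the multiset of its nonzero atoms. It is itself quasiadditive. It determines $n$ modulo $q-1$, and it determines $f(n)$, which is the sum or product of the values $f(A)$ over the atoms $A$ of $n$ \cite{KW}.

We have $\sum_Aq^{-|A|}=1$, and $\sum_Aq^{-|A|}z^{|A|}<\infty$ for some $z>1$. For quasimultiplicative $F$, induction on the length of a product of atoms gives
\begin{equation}\label{renew}
\sum_Aq^{-|A|}|F(A)|\le1+\eps\quad\Longrightarrow\quad \E_{v<q^\ell}|F(v)|\le q^r(1+\eps)^{\ell+r}.
\end{equation}

Remove the first $r$ and the last $r$ atoms of $v$, and call the rest (possibly empty) the \emph{core}. The \emph{class} of $v$ consists of the words obtained by permuting the atoms of the core. A nonempty core is preceded by $0^r$ inside $v$. Hence replacing a factor of an expansion by a word of the same class does not change the census.

Given $\eps$ and $L$, call a word of length $\ell$ \emph{tame} if its atoms longer than $L$ have total length at most $\eps\ell$.

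\begin{lemma}\label{tame}
For $\eps>0$ and sufficiently large $L$, all but $O(q^{(1-c)\ell})$ words of length $\ell$ are tame. The tame words lie in $O(q^{2\eps\ell})$ classes.
\end{lemma}

\begin{proof}
Let $F(A)=z^{|A|}$ if $|A|>L$, and $F(A)=1$ otherwise. Then $\sum_Aq^{-|A|}F(A)\to1$ as $L\to\infty$, so \eqref{renew} and Markov's inequality give the first claim. A class is determined by the concatenation of the long atoms, the multiplicities of the short ones, and a bounded amount of information on the $2r$ outer atoms. This leaves $q^{\eps\ell}\ell^{O(1)}$ possibilities.
\end{proof}

\begin{lemma}\label{good}
For $\eps>0$ there are $c,\delta,\ell_0>0$ such that, for $\ell\ge\ell_0$, all but $q^{(1-c)\ell}$ words of length $\ell$ lie in \emph{good} classes $\mathcal C$, meaning that
\begin{itemize}
\item $|\mathcal C|\ge q^{(1-\eps)\ell}$;
\item $|\E_{v\in\mathcal C}\,e(\alpha v)|\le1-\delta$ for every reduced fraction $\alpha$ whose denominator is at most $q^{\ell/3}$, is coprime to $q$ and does not divide $q-1$.
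\end{itemize}
\end{lemma}

\begin{proof}
The first property follows from Lemma~\ref{tame} with $\eps/3$.

Put $\kappa=q^{-r}/(4r)$. Call a position $i$ \emph{marked} if the positions $i-L,\dots,i$ lie in the core and contain the factor $0^r010^r$. Call a word \emph{regular} if its core has at least $\kappa\ell$ atoms and at most $\kappa\ell/2$ positions are unmarked. Apply Chernoff's inequality to disjoint factors of length $r$ and of length $L/2$, and bound the outer atoms by Lemma~\ref{tame}. For large even $L$, this shows that irregular words are exponentially rare. So it suffices to treat classes in which at least half of the words are regular.

Let $\theta=(q-1)\alpha$. Then $\|q^i\theta\|\ge q^{-\ell/3}$ for all $i\ge0$, and multiplication by $q$ multiplies this distance by $q$ while it is below $1/(2q)$. Hence $\|q^i\theta\|\ge1/(2q)$ for some $i\in[\ell/2,5\ell/6+1]$. The positions $i-L,\dots,i$ lie in the core.

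The cyclic rotations of the core atoms move pairwise different positions to $i$. For a regular word, at least half of them therefore make $i$ marked. A rotation of a uniformly random ordering is uniformly random, so $i$ is marked in at least a quarter of $\mathcal C$.

Consequently, for some $p\in[i-L,i]$, a proportion at least $1/(4L+4)$ of $\mathcal C$ has consecutive core atoms $0$ and $10^r$ with the digit $1$ at position $p$. Exchanging them adds $(q-1)q^p$. This gives disjoint pairs in $\mathcal C$, and each pair shows cancellation because $\|q^p\theta\|\ge q^{-L-1}/2$.
\end{proof}

Let $\Q$ be the space of quasimultiplicative functions of modulus $1$. It is compact under pointwise convergence. Let $\Q_0$ consist of the functions $e(an/(q-1))$ with $a\in\Z$. Write $\partial_hG(v)=G(v+h)\overline{G(v)}$. The Gowers norm on a finite cyclic group is given by $\|G\|_{U^s}^{2^s}=\E\,\partial_{h_1}\cdots\partial_{h_s}G(v)$. The next lemma is analogous to Konieczny's result for the Thue--Morse sequence \cite{Kon}.

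\begin{lemma}\label{gowers}
Let $\mathcal K\subseteq\Q\setminus\Q_0$ be compact and $s\ge2$. There is $\gamma>0$ with the following property. Let $g\in\mathcal K$ and let $v_1,v_2$ be words. For $v\in\Z/q^{\ell+i}\Z$ put $G(v)=g(v_1v'v_2)$, where $v'$ consists of the $\ell$ highest digits of $v$. Then $\|G\|_{U^s}\ll q^{-\gamma\ell}$, uniformly in $g,v_1,v_2,i$.
\end{lemma}

\begin{proof}
Suppose that $g\in\Q$ has all its $s$-fold derivatives equal to $1$. Then $g=e(p)$ for a polynomial $p$ of degree less than $s$. For $q^l\ge s$, the identity $g(q^{l+r}+b)=g(1)g(b)$ therefore extends from $b<q^l$ to all $b\geq 0$. Taking $b=q^{l+r}n$ gives $g(n+1)=g(1)g(n)$. Since $g(q)=g(1)$, we get $g\in\Q_0$.

By compactness, there are thus $L$ and $\delta>0$ such that
\[
\bigl|\E_{v,h_1,\dots,h_s<q^L}\,\partial_{h_1}\cdots\partial_{h_s}g(v)\bigr|\le1-\delta\qquad(g\in\mathcal K).
\]

Choose $\rho\ge r$ with $q^\rho>s+1$, and cut the top $\ell$ positions into segments of length $L+4\rho$. Call a segment clean if $v,h_1,\dots,h_s$ all vanish in its $2\rho$ lowest and $2\rho$ highest positions. In each sum of some of these variables, the central part of a clean segment is enclosed by $\rho$ zeros on either side. Conditionally on all other digits, each clean segment therefore contributes a separate factor of modulus at most $1-\delta$. Segments are clean independently, with a fixed positive probability.
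\end{proof}

\section{Digits of polynomial values}\label{s3}

We need three known estimates.

\emph{Weyl's inequality in several variables} \cite[Theorem 8.6 and erratum]{GT}. Let $p=\sum\theta_{\mathbf i}\mathbf n^{\mathbf i}$ be a real polynomial with bounded degree and boundedly many variables $n_l$, each ranging over $(0,N_l]$ or $(N_l,2N_l]$. Suppose $0<\delta\le1/2$, $|\E\, e(p)|\ge\delta$, and $N_l\ge\delta^{-C}$ for all $l$. Then some $1\le Q\le\delta^{-C}$ satisfies $\|Q\theta_{\mathbf i}\|\le\delta^{-C}\mathbf N^{-\mathbf i}$ for all $\mathbf i\ne0$.

\emph{The bounds of Weyl, Vinogradov and Harman} \cite{IK,Har}. If the leading coefficient of $\theta P$ is within $Q^{-2}$ of a reduced fraction with denominator $Q$, then for $x'\le x$,
\begin{equation}\label{harman}
\sum_{n\le x'}\lambda(n)e(\theta P(n))\ll x^{1+o(1)}\bigl(Q^{-1}+x^{-1/3}+Qx^{-d}\bigr)^{4^{-d}}.
\end{equation}

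\emph{The large sieve} \cite{IK}. If the points $\alpha$ are $q^{-\ell}$-spaced modulo $1$, then
\begin{equation}\label{sieve}
\sum_\alpha|\E_{v<q^\ell}F(v)e(\alpha v)|^2\le2\|F\|_2^2.
\end{equation}

The \emph{Fourier norm} of a function on $\Z/q^L\Z$ is the sum of the moduli of its Fourier coefficients. The following estimate is of the kind used in \cite{Bou}.

\begin{lemma}\label{fourier}
Prescribe the digits on a union of at most $t$ intervals of positions in $[0,L)$. The indicator of the resulting set has Fourier norm at most $(C+CL/(t+1))^{t+1}$. If all prescribed positions are at least $\Gamma$, then every nonzero frequency $\theta$ that occurs satisfies $\|Q\theta\|\ge q^{-L}$ for $1\le Q\le2^\Gamma$.
\end{lemma}

\begin{proof}
For a function $F$ of $\ell$ digits, consider $\sup_\beta\sum_{h<q^\ell}|\E_vF(v)e((\beta+h/q^\ell)v)|$. This quantity is submultiplicative for products of functions of consecutive intervals. It is $1$ for a prescribed interval and $O(\ell+1)$ for a free interval of length $\ell$. The inequality of the arithmetic and geometric means gives the first claim.

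For the second, the indicator is orthogonal to every nontrivial character modulo $q^\Gamma$. So the denominator of $\theta$ divides $q^L$ but not $q^\Gamma$, and hence exceeds $2^\Gamma$.
\end{proof}

With $\zeta$ a uniform residue (or reduced residue) to the relevant modulus, put
\[
\Ss_i(y)=q^i\,\PP(P(\zeta)\equiv y\bmod q^i),\qquad \Ss(y)=D\,\PP(P(\zeta)\equiv y\bmod D).
\]
Also let $\II(y)=((y+1)/X)^{1/(2d)-1}$.

\begin{lemma}\label{hensel}
We have $\|\Ss_{i+1}-\Ss_i\|_1\ll q^{-ci}$. There is $p>1$, independent of $\eta$, such that $\|\Ss_i\|_p\ll1$ for all $i$, and $\|\Ss_j\II\|_p\ll1$ on $[0,X)$.
\end{lemma}

\begin{proof}
Let $i$ be large and $h=\lfloor i/3\rfloor$. With probability $1-O(2^{-h/d})$, the $h$-th power of no prime factor of $q$ divides $P'(\zeta)$. In that case
\[
P(\zeta+q^{2h}t)\equiv P(\zeta)+P'(\zeta)q^{2h}t\pmod{q^{i+1}}
\]
is uniformly distributed on a union of classes modulo $q^i$. This proves the first bound. Interpolating it with $\Ss_i\le q^i$ and summing gives the second. The third follows since $\Ss_j$ has period $R$ and $\II$ is monotone.
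\end{proof}

Let $p'$ be the exponent conjugate to $p$.

\begin{lemma}\label{window}
There is $0<\eta_0\le1/(10d)$ such that $\E_{x_0\le n\le x}|F(P(n))|\ll\|F\|_{p'}$ whenever $F$ is a function of at most $\eta_0k$ consecutive digits in $[0,k)$.
\end{lemma}

\begin{proof}
Let the positions be $[L,L+\ell)$. If $q^{L+\ell}\le x$, use Lemma~\ref{hensel} and H\"older's inequality. If $q^L\ge X/x$, then $\lfloor P(n)/q^L\rfloor$ has density $O(\II(vq^L))$ at $v$ relative to the uniform distribution, and the same argument applies.

Otherwise the positions lie in $[\Gamma,k-\Gamma]$ with $\Gamma=\lfloor\frac12\log_qx\rfloor$. By Lemma~\ref{fourier} and Weyl's inequality, each choice of the digits has probability $q^{-\ell}+O(x^{-c})$. This is $O(q^{-\ell})$ for small $\eta_0$.
\end{proof}

\section{Cancellation for $q$-quasimultiplicative functions}\label{s4}

We begin with a variant of the results of \cite{Hai,Ruz}.

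\begin{lemma}\label{haight}
For $\eps>0$ there are an integer $M$, a set $\HH\subseteq\{0,\dots,M-1\}$ containing $0$, and a union $\mathcal Z$ of at most $\eps M$ residue classes modulo $M$, with the following property. For every integer $i$ there is $h(i)\in\HH$ such that $i-h(i)-h_2-\dots-h_d\in\mathcal Z$ for all $h_2,\dots,h_d\in\HH$.
\end{lemma}

\begin{proof}
Let $M=2^n$ and $t=\lfloor n^{2/3}\rfloor$ with $n$ large. Let $s_2$ be the binary digit sum of the least residue modulo $M$. It is subadditive. Put $\HH=\{h:s_2(h)\le t\}$.

At least half of the residues $y$ satisfy $s_2(y)\le n/2+t$ and contain $t$ disjoint factors $01^{d+2}$. Adding $1$ at the bottom of each factor lowers $s_2$ by $(d+1)t$. So some $h\in\HH$ gives $s_2(y+h+h_2+\dots+h_d)\le n/2-t$ for all $h_l\in\HH$. By Hoeffding's inequality, the set $Z_0=\{s_2\le n/2-t\}$ has density at most $e^{-2t^2/n}$.

With positive probability, $n+1$ random translates of the set of these $y$ cover all residues. Let $-\mathcal Z$ be the union of the corresponding translates of $Z_0$, and apply the above to $-i$.
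\end{proof}

\begin{prop}\label{far}
Let $\mathcal K\subseteq\Q\setminus\Q_0$ be compact. There is $c>0$ such that, uniformly for $g\in\mathcal K$ and $x'\le x$,
\[
\sum_{x_0\le n\le x'}\lambda(n)g(P(n))\ll x^{1-c}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} We use three lengths $\Gamma>\Delta>w$. Each is asymptotic to a small constant times $k$, and these constants are chosen in this order. Both $\Gamma$ and $\Delta$ are multiples of $w$. Put
\[
U=x^{1/100},\qquad V=2^{\Gamma/(8d)},\qquad \T=\{5\Gamma(d+1)^l:1\le l\le d^2+d+2\},
\]
and take $\Gamma$ so small that $10(\Gamma+\max\T)\le\log_qU$.

Apply Vaughan's identity \cite{IK} with both parameters equal to $V$, and split the sums dyadically. In the bilinear sums, apply the Cauchy--Schwarz inequality with the longer variable outside. It then suffices to bound
\[
\Sigma=\E\,\psi\,g(P(a_1b))\qquad\text{or}\qquad\Sigma=\E\,\psi\,g(P(a_1b))\overline{g(P(a_2b))}
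\]
by $x^{-c}$. Here $a_\iota\in(A,2A]$, $b\in(B,2B]$, $x^{9/10}\le AB\le x$ and $B\ge x^{1/3}$. In the first case $1/2\le A\le V^2$, and in the second $A\ge V/2$. The function $\psi(\mathbf a,b)$ is bounded and has bounded variation in $b$. The weight $\lambda=1$ corresponds to the first case with $A=1/2$.

\emph{Step 2: equidistribution.} Let $u$ be uniform in $(U,2U]$, and define $y_{\iota,e}(b)=(a_\iota u)^eP^{(e)}(a_\iota b)/e!$. Then
\[
P(a_\iota(b+ut))=\sum_{e=0}^dy_{\iota,e}(b)t^e,\qquad y_{\iota,e}(b)\asymp q^{T_e}:=A^dB^{d-e}U^e.
\]
Fix an integer $t$. Let $S_{\iota,e}\subseteq[\Gamma,T_e-\Gamma)$ be unions of boundedly many intervals, of total size $|S|$. We claim that the digits of the numbers $y_{\iota,e}(b-ut)$ in these positions take any prescribed values with probability
\begin{equation}\label{equi}
q^{-|S|}+O(x^{-c_1}),
\end{equation}
where $c_1>0$ does not depend on $\Delta$ or $w$. If all $S_{\iota,0}$ are empty, we also claim that the conditional probability given $(\mathbf a,b)$ differs from $q^{-|S|}$ by $O(x^{-c_1})$ on average.

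Expand by Lemma~\ref{fourier}, at a cost of $k^{O(1)}$, and consider a nonzero phase $\sum\theta_{\iota,e}y_{\iota,e}(b-ut)$. Choose $\iota$ and a minimal $e$ with $\theta_{\iota,e}\ne0$. The coefficient of $a_\iota^db^{d-e}u^e$ is a bounded nonzero integer times $\theta_{\iota,e}$. Moreover $\|Q\theta_{\iota,e}\|\ge q^{\Gamma-T_e}$ for $1\le Q\le2^\Gamma$. Weyl's inequality therefore gives a power saving. In the first case we apply it for fixed $a_1$, which is possible because $A^d\le2^{\Gamma/4}$. For the conditional claim, take the mean square of the average over $u$. The same monomial then occurs with the same coefficient.

\emph{Step 3: choice of shifts.} Let $\Delta\sim\eps k$, and take $M,\HH,\mathcal Z$ from Lemma~\ref{haight} for this $\eps$. \emph{Window} $i$ is the set of positions $[iw,(i+1)w)$. We consider the boundedly many windows that cover $P(a_\iota b)$. Let $L_0$ be a multiple of $w$ nearest to $T_1-\frac12\log_qU$, and put
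\[
K=[L_0,L_0+\Delta),\qquad K^+=[L_0-(M+2)w,\,L_0+\Delta).
\]
For each $i$, choose $\tau(i)\in\T$ such that
\begin{itemize}
\item[(i)] $iw-\tau(i)-\tau_2-\dots-\tau_e$ has distance more than $2\Gamma$ from each of $0,T_1,\dots,T_d$, for all $1\le e\le d$ and $\tau_l\in\T$;
\item[(ii)] $|iw-\tau(i)-(L_0-\tau)|>2\Gamma$ for all $\tau\in\T\setminus\{\tau(i)\}$.
\end{itemize}
This is possible. Sums of at most $d$ elements of $\T$ are multiples of $5\Gamma$ and determine their summands, so (i) excludes at most $d(d+1)$ choices. Differences of distinct elements are distinct, so (ii) excludes at most one.

Introduce $s=|\T||\HH|$ variables $m_{\tau,h}$, uniform on the integers in $[0,q^{w/(2d)})$, and set
\[
t_\tau=\sum_{h\in\HH}m_{\tau,h}q^{hw}<q^{Mw},\qquad t=\sum_{\tau\in\T}q^\tau t_\tau\le U^{1/10}.
\]
Call a pair $(\iota,i)$ \emph{active} unless $\iota=1$ and the windows $i-1,i,i+1$ lie in $K$. For each active pair, each $1\le e\le d$ and all $(\tau_l,h_l)\in\T\times\HH$, we require that windows $z-3,\dots,z+1$ of $y_{\iota,e}(b)$ vanish, where
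\[
z=i-\bigl(\tau(i)+\tau_2+\dots+\tau_e\bigr)/w-\bigl(h(i)+h_2+\dots+h_e\bigr).
\]
Digits in negative positions count as zero.

By (i), each requirement either holds automatically or concerns positions in $[\Gamma,T_e-\Gamma)$. Let $S$ be the collection of the latter positions. Every $z$ lies in one of $O_d(1)$ translates of $\mathcal Z$, so $|S|=O_d(\eps k)$. This is the purpose of Lemma~\ref{haight}. We choose $\eps$ so small that $q^{2|S|+2(|\T|+1)\Delta}\le x^{\min(c_1/2,\,1/10)}$.

Let $\omega(b)$ be $q^{|S|}$ times the indicator of all the requirements. It also depends on $\mathbf a$ and $u$. Substitute $b-ut$ for $b$ and use the conditional form of \eqref{equi}. For fixed $t$ and any bounded function $\Psi$ that does not depend on $u$, we get
\begin{equation}\label{shift}
\E\,\omega(b)\Psi(\mathbf a,b+ut)=\E\,\Psi(\mathbf a,b)+O(x^{-c}).
\end{equation}

\emph{Step 4: elimination of the active windows.} Call $y$ \emph{typical} if each of its windows contains $0^r$. For such $y$, the atoms whose last nonzero digit lies in window $i$ are determined by windows $i-1,i,i+1$. So $g(y)$ is a product of unimodular functions of three consecutive windows. Dividing by the same factorisation of $g(y|_K)$, where $y|_K$ is the word in positions $K$, we obtain
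\[
g(y)=g(y|_K)\prod_{(1,i)\text{ active}}F_i(y),
\]
with $F_i$ a unimodular function of windows $i-1,i,i+1$.

By Lemma~\ref{window} at scale $4AB$ and the divisor bound, $P(a_\iota b)$ is typical with probability $1-O(q^{-cw})$. By \eqref{shift}, the same holds for $P(a_\iota(b+ut))$ under the weight $\omega$.

Let $(\iota,i)$ be active, and let $t'$ be $t$ with $m_{\tau(i),h(i)}$ replaced by $0$. Expand the difference $\sum_ey_{\iota,e}(b)(t^e-t'^e)$ into monomials in the $m_{\tau,h}$. If $\omega(b)\ne0$, each coefficient is congruent modulo $q^{(i+2)w}$ to a number in $[0,q^{(i-3)w})$. The values of the monomials sum to at most $ds^dq^{w/2}\le q^w$. So the difference is congruent to a number in $[0,q^{(i-2)w})$. If $P(a_\iota(b+ut'))$ is typical, a zero in its window $i-2$ stops the carry. Thus windows $i-1,i,i+1$ are the same for $t$ and $t'$, and the corresponding factor does not depend on $m_{\tau(i),h(i)}$.

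It remains to describe the digits in $K$. Let $v_0$ be the word in positions $K^+$ of $y_{1,0}(b)$, and $v_\tau$ the word in positions $K^+-\tau$ of $y_{1,1}(b)$. Regard them as elements of $\Z/q^{|K^+|}\Z$. The terms $y_{1,e}(b)t^e$ with $e\ge2$ are $O(q^{L_0}x^{-1/4})$. Hence the word in positions $K^+$ of $P(a_1(b+ut))$ equals
\[
v_0+\sum_\tau v_\tau t_\tau+\vartheta\qquad\text{with }0\le\vartheta<q^{(M+1)w}.
\]
Subtracting $\vartheta$ does not affect $K$ unless the window just below $K$ vanishes. This has weighted probability $O(q^{-cw})$, as before.

Let $G(v)$ be the value of $g$ on the top $\Delta$ digits of $v$. Using \eqref{shift} and the bounded variation of $\psi$, we have shown that
\[
\Sigma=\E\,\omega\,\psi\;\E_{\mathbf m}\,G\Bigl(v_0+\sum_\tau v_\tau t_\tau\Bigr)\prod_{\tau,h}\Psi_{\tau,h}+O(x^{-c}),
\]
where $|\Psi_{\tau,h}|\le1$ and $\Psi_{\tau,h}$ does not depend on $m_{\tau,h}$. Apply the Cauchy--Schwarz inequality once in each $m_{\tau,h}$, and then H\"older's inequality with the weight $\omega$. This gives
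\begin{equation}\label{box}
|\Sigma|^{2^s}\ll\E_{\mathbf m^0,\mathbf m^1}\E\,\omega\prod_{\epsilon\in\{0,1\}^s}G_\epsilon\Bigl(v_0+\sum_\tau v_\tau t^\epsilon_\tau\Bigr)+x^{-c}.
\end{equation}
Here $G_\epsilon$ is $G$ or $\overline G$, and $t^\epsilon_\tau$ takes each variable from $\mathbf m^0$ or $\mathbf m^1$ according to $\epsilon$.

\emph{Step 5: the remaining average.} Pairs $\mathbf m^0,\mathbf m^1$ that agree in some coordinate contribute $O(q^{-w/(2d)})$. Fix any other pair. The $2^s$ vectors $(t^\epsilon_\tau)_\tau$ are then distinct.

By \eqref{equi}, we may replace the digits involved by independent uniform ones, with error $O(x^{-c})$. By (ii) and the definition of active pairs, only $O_d(Mw)$ positions of $S$ belong to the words $v_\tau$. After averaging over the other positions, $\omega$ becomes a function $\omega'\le q^{O_d(Mw)}$ of the $v_\tau$ that does not depend on $v_0$.

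Translating $v_0$ fixes $\omega'$. For $\epsilon\ne0$, choose $\tau$ with $t_\tau^\epsilon\ne t_\tau^0$. Adding $(-t^\epsilon_\tau h,h)$ to $(v_0,v_\tau)$ fixes the argument of $G_\epsilon$ and moves that of $G_0$ by $(t^0_\tau-t^\epsilon_\tau)h$. Apply the Cauchy--Schwarz inequality in these $n=2^s$ directions. The inner average in \eqref{box} is then at most
\[
q^{O_d(Mw)}\bigl(\E\,\partial_{\kappa_1h_1}\cdots\partial_{\kappa_nh_n}G(v)\bigr)^{2^{-n}},\qquad0<|\kappa_l|\le q^{Mw}.
\]
For each fixed $h_l$, the average over the other variables is nonnegative. So $\kappa_lh_l$ can be replaced by $h_l$ at the cost of a factor $|\kappa_l|$. By Lemma~\ref{gowers}, the bound becomes
\[
q^{O_d(Mw)}\|G\|_{U^n}\ll q^{O_d(Mw)-\gamma\Delta}.
\]
Neither $M$ nor $\gamma$ depends on $w$. Taking $w/k$ small completes the proof.
\end{proof}

\section{Comparison with the model}\label{s5}

Fix $x'\le x$ and define measures on $[0,X)$ by
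\[
\nu(y)=\frac1x\sum_{\substack{x_0\le n\le x'\\P(n)=y}}\lambda(n),\qquad \nu^*(y)=\frac1x\int_{x_0}^{x'}\PP(Y=y\mid\xi=t)\,dt.
\]
We write $\nu(F)=\sum_y\nu(y)F(y)$. All estimates are uniform in $x'$.

\subsection{A major arc approximation}

Let $\F$ be the set of fractions modulo $1$ whose denominator is at most $R$ and coprime to $q$. It has at most $R^2$ elements and is $R^{-2}$-spaced. Put $H=X/R^{3d+1}$ and
\[
\gamma_\alpha(y)=\E_{0\le h<H}\,\nu(y+Rh)e(-\alpha h).
\]
Partition $[0,X)$ into \emph{boxes} $\{y_0+Rh:0\le h<H/R^3\}$ by fixing the $j$ lowest and the $(3d+3)j$ highest digits. For $y=y_0+Rh$ in such a box, define
\[
\nu^\sharp(y)=\sum_{\alpha\in\F}\gamma_\alpha(y_0)e(\alpha h),\qquad J(y)=\frac{|I|}{xRH},
\]
where $I=\{t\in[x_0,x']:y_0\le P(t)<y_0+RH\}$. Note that $|\gamma_\alpha|\le\gamma_0$ and $J\ll\II/X$.

\begin{lemma}\label{major}
For small $\eta$, the following statements hold.
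\begin{itemize}
\item[(a)] If $\alpha$ has denominator $m$, then $\gamma_\alpha(y_0)\ll k^Cm^{-1/(3d)}\Ss_j(y)J(y)+R^{-9}/X$.
\item[(b)] The terms with $m\mid q-1$ contribute $(1+O(E))\Ss(y)J(y)+O(R^{-9}/X)$ to $\nu^\sharp(y)$.
\item[(c)] $\sum_y|\Ss(y)J(y)-\nu^*(y)|\ll1/R$.
\item[(d)] $\sum_y(\nu-\nu^\sharp)(y)e(-\theta y)\ll X^{-c_2}$ for all real $\theta$, where $c_2=c_2(\eta)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that, for intervals $I\subseteq[1,x]$ and moduli $m'\le qR^2$,
\begin{equation}\label{pnt}
\sum_{\chi\bmod m'}\Bigl|\sum_{n\in I}\Lambda(n)\chi(n)-1_{\chi=\chi_0}|I|\Bigr|\ll k^C|I|+xR^{-3d-11},
\end{equation}
and that $k^C$ can be replaced by $E$ if $m'=D$.

Use the explicit formula with height $T=R^{3d+14}$ on $I\cap[\sqrt x,x]$. This bounds the left side by $|I|\sum x^{(\beta-1)/2}+O(xR^{-3d-11})$, where $\beta\ge1/2$ runs over the real parts of the zeros up to height $T$. The number of these zeros with real part at least $\beta$ is $O((m'T)^{3(1-\beta)}k^{14})$ \cite[Theorem 12.1]{Mon}. For small $\eta$, the sum is therefore $O(k^{15}x^{(\beta^*-1)/4})$, where $\beta^*$ is the largest real part.

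For moduli with a fixed set of prime factors, Iwaniec \cite[Theorem 2]{Iwa} proved that $1-\beta\gg(\log m'T\,\log\log m'T)^{-3/4}$, except possibly for a real zero of a real character. The real characters modulo $D$ are induced by a fixed finite set of characters, so their real zeros stay away from $1$. This proves \eqref{pnt} in both forms.

For (a), split the sum over $n\in I$ that defines $\gamma_\alpha(y_0)$ into the classes modulo $R$ on which $P(n)\equiv y$. The phase is a constant times $e(bP(n)/m)$ with $(b,m)=1$. The complete sums of $e(bP(n)/m)$ and of $\chi(n)e(bP(n)/m)$ modulo $m$ are $O(m^{1-1/(3d)})$, by the estimates of Hua and of Cochrane and Zheng \cite{CZ}. For $\lambda=1$ this gives (a) directly. For $\lambda=\Lambda$, expand the class condition and the phase in characters modulo $Rm$. The coefficients are $O(km^{-1/(3d)}/\varphi(R))$, and \eqref{pnt} applies.

The contribution in (b) equals $(q-1)/(Hx)$ times the sum of $\lambda(n)$ over $n\in I$ with $P(n)\equiv y\pmod D$. So (b) follows from \eqref{pnt} with $m'=D$, or trivially if $\lambda=1$.

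For (c), the measure $dt/x$ on $[x_0,x']$ is mapped by $P$ to a density that is monotone on its support and is $O(X^{-1}(y/X)^{1/d-1})$. Both terms in (c) are $\Ss(y)\le D$ times an average of this density within distance $RH$ of $y$. Hence the sum is $O(D(RH/X)^{1/d})=O(R^{-2})$.

For (d), put $\nu^\flat(y)=\sum_\alpha\gamma_\alpha(y)$ for $y\in\Z$. Shifting the range of $h$ shows that $\nu^\sharp$ and $\nu^\flat$ differ by $O(1/R)$ in $\ell^1(\Z)$. Here the negative $y$ contribute at most $R^2\nu([0,RH))\ll k/R$, which we absorb in the final bound. The Fourier transform of $\nu^\flat$ is that of $\nu$ multiplied by
\[
\sum_{\alpha\in\F}\E_{h<H}\,e((R\theta-\alpha)h).
\]
All terms but the nearest one contribute $O(R^4/H)$ in total, so this factor is bounded. Suppose $\theta$ is within $2^j/X$ of a fraction with denominator at most $2^j$. Then $R$ times that fraction lies in $\F$, and the factor is $1+O(1/R)$. For all other $\theta$, Dirichlet's theorem and \eqref{harman} show that the Fourier transform of $\nu$ is $O(2^{-cj})$.
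\end{proof}

\subsection{A uniform estimate}

Cut the positions into windows of length $\ell=\lfloor\eta_0k/4\rfloor$, numbered from $0$. Let $\G$ be the set of $y<X$ for which every complete odd-numbered window contains $0^r$. By Lemmas~\ref{hensel} and~\ref{major}(a), the function $X\gamma_0(y_0)$ of $y$ has $L^p$-norm $O(k^C)$. Lemma~\ref{window} and H\"older's inequality thus give
\begin{equation}\label{Gc}
\nu(\G^c)+|\nu^\sharp|(\G^c)\ll R^2X^{-c_3},
\end{equation}
with $c_3$ independent of $\eta$. We take $\eta$ so small that this is $O(X^{-c_3/2})$.

\begin{lemma}\label{product}
There is $p_0$ with the following property. If $F$ is quasimultiplicative and $\sum_Aq^{-|A|}|F(A)|^{p_0}\le1+\eps\le2$, then
\[
\nu(|F|1_\G)+|\nu^\sharp(F1_\G)|\ll k^C(1+\eps)^k.
\]
If $\mathcal K\subseteq\Q\setminus\Q_0$ is compact, then $\nu^\sharp(g1_\G)\ll X^{-c}$ uniformly for $g\in\mathcal K$.
\end{lemma}

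\begin{proof}
In each complete odd window, cut just above the lowest occurrence of $0^r$. There are $k^{O(1)}$ patterns of cuts. On each pattern, $F1_\G$ is a product of boundedly many functions $F_i$ of consecutive segments of length at most $3\ell$. Each $F_i$ is $F$ times an indicator that depends only on digits in odd windows. By \eqref{renew}, $\prod_i\|F_i\|_{p_0}\ll(1+\eps)^k$. H\"older's inequality and Lemma~\ref{window} give the bound for $\nu$ if $p_0$ is large.

For small $\eta$, three interior segments, say those of $F_2,F_3,F_4$, have length at least $\ell\geq 2j$ and avoid the digits fixed in a box. On each box, the average of $e(\alpha h)\prod F_i$ factors over the segments. Multiplication by $q$ permutes $\F$. So by \eqref{sieve} and the Cauchy--Schwarz inequality, the product of the factors belonging to $F_2$ and $F_3$ has absolute sum at most $2\|F_2\|_2\|F_3\|_2$ over $\alpha\in\F$. Hence
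\[
\Bigl|\nu^\sharp\Bigl(\prod_i F_i\Bigr)\Bigr|\le2\|F_2\|_2\|F_3\|_2\sum_y\gamma_0(y_0)\prod_{i\ne2,3}|F_i|\ll k^C\prod_i\|F_i\|_{p_0}.
\]

For $g\in\mathcal K$, we also use the factor belonging to $F_4$. Fix all its digits outside one even window and apply Lemma~\ref{gowers} with $s=2$. The $U^2$-norm bounds the Fourier coefficients, and passing to an arbitrary real frequency costs a factor $O(k)$. So this factor is $O(kq^{-\gamma\ell})$.
\end{proof}

\begin{prop}\label{uniform}
There is $c_4>0$ such that $(\nu-\nu^\sharp)(g)\ll X^{-c_4}$ uniformly for all $g\in\Q$.
\end{prop}

\begin{proof}
By Proposition~\ref{far}, Lemma~\ref{product} and \eqref{Gc}, it suffices to treat an open neighbourhood of $\Q_0$. Write $g=g_0g'$ with $g_0\in\Q_0$. For complex $z$, define
\[
g_z(y)=\prod_A\bigl(1+z^{|A|}(g'(A)-1)\bigr),
\]
where the product runs over the atoms of $y$. This function is quasimultiplicative. Consider the polynomial $\Pi(z)=(\nu-\nu^\sharp)(g_0g_z1_\G)$.

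Expand $g_z=\sum_Tz^{|T|}g^{(T)}$, where $T$ is the set of positions covered by the atoms for which the second summand is chosen. If $|T|=t$, then $|g^{(T)}|\le2^t$, and $g^{(T)}$ depends on at most $(r+1)t$ digits lying in at most $t$ intervals. By Lemma~\ref{fourier}, the Fourier norm of $g_z$ is
\[
\ll k+k\sum_{t\ge1}(C|z|k^2/t^2)^t\ll k\exp\bigl(C\sqrt{|z|}\,k\bigr).
\]
This also bounds $|g_z|$. By Lemma~\ref{major}(d) and \eqref{Gc}, there are therefore $z_0<1$ and $c>0$, independent of $g$, such that $\Pi(z)\ll X^{-c}$ for $|z|=z_0$.

Fix $z_1>1$ with $\sum_Aq^{-|A|}z_1^{p_0|A|}<\infty$. By dominated convergence, the condition
\[
\sum_Aq^{-|A|}\bigl(1+z_1^{|A|}|g'(A)-1|\bigr)^{p_0}<1+\eps
\]
defines an open neighbourhood of $g_0$. On it, Lemma~\ref{product} gives $\Pi(z)\ll k^C(1+\eps)^k$ for $|z|=z_1$. For small $\eps$, Hadamard's three-circle theorem gives a power saving for $\Pi(1)$. Since $g_0g_1=g$, another application of \eqref{Gc} finishes the proof.
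\end{proof}

\subsection{Functions of the census}

Call $y$ \emph{admissible} if $P(\zeta)\equiv y\pmod{q-1}$ has positive probability. For such $y$ we have $\Ss(y)\asymp\Ss_j(y)$.

\begin{prop}\label{relative}
Let $W\colon[0,X)\to[0,1]$ depend only on the census and be supported on admissible integers. Then $\nu^\sharp(W)=(1+O(E))\nu^*(W)+O(X^{-c})$.
\end{prop}

\begin{proof}
By Lemma~\ref{major}(b) and (c), we only need to bound the terms whose denominator $m$ does not divide $q-1$. Let $\F_M$ be the set of those with $M<m\le2M$, where $M\le R$ is a power of $2$.

Apply Lemma~\ref{good} with $\eps=1/(18d)$, and put $\ell=\max(\ell_0,\lceil3\log_q2M\rceil)$. For small $\eta$, the free positions of a box contain $n\ge\max(6,k/(2\ell))$ disjoint windows of length $\ell$. Partition each box into \emph{cells} by fixing the class in each window and all remaining digits. Then $W$ is constant on each cell. Call a cell good if at least half of its classes are good.

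If $\ell_0$ is large, the other cells make up a proportion at most $2^nq^{-c\ell n/2}\le X^{-c/8}$ of each box. This $c$ does not depend on $\eta$. Since $\sum_y\gamma_0(y_0)\ll1$, they contribute $O(R^2X^{-c/8})$, which is a power saving for small $\eta$.

On a good cell, the average of $e(\alpha h)$ factors over the windows. Apply \eqref{sieve} to two good classes, and the second property of Lemma~\ref{good} to the other good classes. This gives
\[
\sum_{\alpha\in\F_M}\bigl|\E_{\text{cell}}\,e(\alpha h)\bigr|\le2q^{\eps\ell}(1-\delta)^{n/2-2}\ll M^{1/(6d)}e^{-ck/\log2M}.
\]
By Lemma~\ref{major}(a), the good cells therefore contribute
\[
\ll k^CM^{-1/(6d)}e^{-ck/\log2M}\sum_y\Ss(y)J(y)W(y)+R^{-8}.
\]
The factor in front of the sum is $O(e^{-c\sqrt k})$. Sum over $M$ and use Lemma~\ref{major}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W$ be the indicator of $f(y)\in S$. It depends only on the census. Inadmissible integers have mass $0$ under $\nu^*$ and mass $O(k^2/x)$ under $\nu$.

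Take $\eps=c_4/4$ and a large $L$ in the definition of tame words of length $k$. Tameness depends only on the census. The words that are not tame have mass $O(X^{-c})$ under both measures. For $\nu$, apply Lemma~\ref{product} and \eqref{Gc} to the function $F$ from the proof of Lemma~\ref{tame}, with $z=z_1$. For $\nu^*$, use Lemmas~\ref{tame}, \ref{hensel} and \ref{major}(c) with H\"older's inequality.

We may thus assume that $W$ is supported on tame admissible integers. By Lemma~\ref{tame}, it is then a sum of $O(X^{2\eps})$ indicators of single censuses. By Fourier inversion in the multiplicities of the atoms, each such indicator is an average of unimodular multiples of functions in $\Q$. Proposition~\ref{uniform} gives $(\nu-\nu^\sharp)(W)\ll X^{-c_4/2}$. Proposition~\ref{relative} now yields
\[
\nu(W)=(1+O(E))\nu^*(W)+O(x^{-c}).
\]

In the first setting, take $x'=x$. In the second, discard proper prime powers and remove the weight $\log n$ by partial summation in $x'$. This uses only nonnegative weights, so the relative error is preserved. Finally, divide by the same formula for $W=1$.
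\end{proof}

\begin{remark}
Take $P(t)=t$, the second setting, $r\ge2$, and $f$ equal to the census. At least $x^{1-O(1/r)}$ elements of $\B\cap[x/q^2,x]$ are coprime to $q(q-1)$. Let $S$ consist of the censuses of the composite ones or of the prime ones, whichever are more numerous. In the first case, the left side in Theorem~\ref{main} vanishes. In the second, it exceeds the main term by a factor of order $\log x$. So the additive error is necessary, and $c=O(1/r)$.
\end{remark}

\section{Large deviations and a local limit theorem}\label{s6}

We now evaluate the model. The results hold in both settings, and the constants may now depend on $f$. A \emph{fibre of level $i$} is a set of integers $y<X$ with prescribed $i$ highest digits, $i$ lowest digits, and residue modulo $q-1$.

\begin{lemma}\label{fibre}
For $1\le i\le j$, the law of $Y$ is within $O(q^{-ci})$ in total variation of a mixture of uniform distributions on fibres of level $i$. Its density relative to the uniform distribution on $[0,X)$ is bounded in $L^p$.
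\end{lemma}

\begin{proof}
The density of $P(\xi)$ is monotone on its support and is $O(\II/X)$. Making it constant on intervals of length $q^{k-i}$ thus costs $O(q^{-i/(2d)})$. By Lemma~\ref{hensel}, making the law of $P(\zeta)$ depend only on the class modulo $(q-1)q^i$ costs $O(q^{-ci})$. After these changes, the law of $Y$ is within $O(Dq^{i-k})$ of a mixture as required. The last claim follows from $X\,\PP(Y=y)\ll\Ss_j(y)\II(y)$.
\end{proof}

For quasimultiplicative $F$, the decomposition into atoms gives the following form of the generating function in \cite{KW}:
\begin{equation}\label{gf}
u_n(F):=\E_{y<q^n}F(y)=q^r[z^{n+r}]\Bigl(1-\sum_AF(A)(z/q)^{|A|}\Bigr)^{-1}.
\end{equation}
For $F\equiv1$, the denominator has a simple zero at $1$ and no other zero in $|z|\le1$. For all other $F\in\Q$, it has no zero there, by the triangle inequality and the presence of the atom $0$. For real-valued quasiadditive $f$, put
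\[
\mu=q^{-r}\sum_Aq^{-|A|}f(A),\qquad\sigma^2=q^{-r}\sum_Aq^{-|A|}(f(A)-\mu|A|)^2.
\]
Here $\sum_Aq^{-|A|}|A|=q^r$, and $\sigma>0$ unless $f\equiv0$.

Our first result has the hypothesis of the main theorem of \cite{KW}, stated for the logarithm. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{cramer}
Let $f\not\equiv0$ be real-valued and $q$-quasiadditive with $f(n)=O(\log n)$. For small $t$, let $\beta(t)$ be the solution near $0$ of $\sum_Aq^{-|A|}e^{tf(A)-\beta(t)|A|}=1$, so that $\beta'(0)=\mu$ and $\beta''(0)=\sigma^2$.

Then $f(P(N))$ has mean $\mu k+O(1)$ and variance $\sigma^2k+O(1)$. There is $\delta>0$ such that, uniformly for $0\le t\le\delta$ and with $v=t\sqrt{k\beta''(t)}$,
\[
\PP\bigl(f(P(N))\ge k\beta'(t)\bigr)=e^{k(\beta(t)-t\beta'(t))+v^2/2}\,(1-\Phi(v))\bigl(1+O(t+k^{-1/2})\bigr).
\]
Lower tails are obtained by replacing $f$ with $-f$.
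\end{theorem}

\begin{proof}
For small complex $t$ and $g_0\in\Q_0$, perturbation of the poles in \eqref{gf} gives $u_n(g_0e^{tf})\ll|e^{n\beta(t)}|$.

On a fibre of level $i$, express the congruence by the functions $g_0$. Cut the free digits at their highest and lowest occurrences of $0^r$. These lie at distances $l_1,l_2$ from the ends with probability $O(q^{-c(l_1+l_2)})$, and the digits between them are uniform. The outer parts contribute $e^{O(|t|(i+l_1+l_2))}$. With probability $O(X^{-c})$ there are no two disjoint occurrences, and we bound trivially. So the average of $e^{tf}$ over the fibre is $O(e^{C|t|i}|e^{k\beta(t)}|)$.

By Lemma~\ref{fibre} and telescoping, the law of $Y$ is a sum over $i\le j$ of signed mixtures of level $i$ with total mass $O(q^{-ci})$, plus a remainder of mass $O(x^{-c})$. Hence $e^{-k\beta(t)}\E\, e^{tf(Y)}$ is analytic and uniformly bounded in a fixed disc. It equals $1$ at $t=0$. In a smaller disc, therefore,
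\[
\E\, e^{tf(Y)}=\exp\bigl(k\beta(t)+O(|t|)\bigr)
\]
with an analytic error term. This gives the mean and variance of $f(Y)$.

Now tilt the law of $f(Y)$ by $e^{tf(Y)}$. By Esseen's smoothing inequality, as in the quasi-power theorem \cite{Hwa}, the distribution function $F_t$ of $(f(Y)-k\beta'(t))/\sqrt{k\beta''(t)}$ under the tilted law is $\Phi+O(k^{-1/2})$, uniformly in $t$. Thus
\[
\PP(f(Y)\ge k\beta'(t))=e^{k(\beta(t)-t\beta'(t))+O(t)}\int_{[0,\infty)}e^{-vu}\,dF_t(u).
\]
The integral is $e^{v^2/2}(1-\Phi(v))+O(k^{-1/2})$, and its main term has order $1/(1+v)$. This proves the formula for $Y$.

Theorem~\ref{main} transfers it to $P(N)$, since $x^{-c}$ is negligible for small $\delta$. It also transfers the moments, since $f=O(k)$.
\end{proof}

The theorem covers deviations up to a fixed multiple of $k$, but not all possible deviations. The next result needs no growth condition.

\begin{theorem}\label{local}
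Let $f$ be an integer-valued $q$-quasiadditive function whose values have greatest common divisor $1$, and suppose that $\sum_Aq^{-|A|}f(A)^2<\infty$. Let $d_f$ be the greatest common divisor of the numbers $f(n)-nf(1)$, which divides $q-1$. Then, uniformly in $m\in\Z$,
\[
\PP\bigl(f(P(N))=m\bigr)=\frac{d_f\,\PP\bigl(f(1)P(\zeta)\equiv m\bmod d_f\bigr)}{\sigma\sqrt{2\pi k}}\;e^{-(m-\mu k)^2/(2\sigma^2k)}+o(k^{-1/2}).
\]
\end{theorem}

\begin{proof}
Since $f(q)=f(1)$ and $f(1)$ is coprime to $d_f$, we have $d_f\mid q-1$.

First let $y<q^n$ be uniform subject to $y\equiv b\pmod{q-1}$. Apply Fourier inversion with the functions $F=e(\theta f)g_0$, where $\theta\in[0,1)$ and $g_0\in\Q_0$. We have $F\equiv1$ for exactly $d_f$ pairs $(\theta,g_0)$, one for each $\theta\in\frac1{d_f}\Z$. Away from these pairs, $u_n(F)$ is exponentially small by \eqref{gf} and compactness.

At distance $\theta$ from such a pair, the denominator in \eqref{gf} has one simple zero $z(\theta)$ near $1$. The denominator has a second-order expansion at $(\theta,z)=(0,1)$, because $f(A)$ has a second moment and $|A|$ has an exponential moment. This gives
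\[
\log z(\theta)=-2\pi i\mu\theta+2\pi^2\sigma^2\theta^2+o(\theta^2).
\]
Moreover, $u_n(F)=(1+o(1))z(\theta)^{-n}+O(e^{-cn})$, where $o(1)$ refers to $\theta\to0$. Integrating, we obtain uniformly in $m$
\begin{equation}\label{llt}
\PP(f(y)=m)=\frac{d_f\,1_{m\equiv f(1)b\ (d_f)}}{\sigma\sqrt{2\pi n}}\,e^{-(m-\mu n)^2/(2\sigma^2n)}+o(n^{-1/2}).
\end{equation}

By Theorem~\ref{main} and Lemma~\ref{fibre}, we may replace $P(N)$ by a mixture of fibres of level $i=\lfloor\log^2k\rfloor$. Cut the free digits at their highest and lowest occurrences of $0^r$. With probability $1-O(1/k)$, these lie within $i$ positions of the ends. Given the outer parts, the inner part is uniform with $n=k-O(i)$ digits, subject to a congruence modulo $q-1$. So \eqref{llt} applies to it.

For uniform digits, the atoms that meet the outer $2i$ positions at either end contribute $O(i)$ to $f$ in mean absolute value. By the $L^p$-bound of Lemma~\ref{fibre}, the outer parts therefore contribute $o(\sqrt k)$ in probability in our mixture. The right side of \eqref{llt} is uniformly $O(k^{-1/2})$, and the Gaussian density is uniformly continuous. Averaging over the outer parts proves the theorem.
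\end{proof}

We close with some of the examples from \cite{KW}. In each of them $q=2$, so $d_f=1$ where it is defined.

\begin{example}
The Hamming weight of the nonadjacent form has $\mu=1/3$ and $\sigma^2=2/27$. The number of blocks $0101$ has $\mu=1/16$ and $\sigma^2=17/256$. Theorems~\ref{cramer} and~\ref{local} apply to both functions at $P(n)$ and at $P(p)$, for every $P$.
\end{example}

\begin{example}
Theorem~\ref{cramer} applies to the logarithm of the number of optimal $\{0,1,-1\}$-representations, with $\mu\approx0.060829$ and $\sigma^2\approx0.038212$. Theorem~\ref{main} also gives the distribution of this number itself, in total variation.
\end{example}

\begin{example}
Theorem~\ref{main} covers the run length transform of every sequence, however fast it grows. For an additive example, let $f(n)$ be the sum of $\lfloor(4/3)^l\rfloor$ over the lengths $l$ of the runs of ones in $n$. This function can be as large as a power of $n$, so the theorem of \cite{KW} does not apply. Since $\sum_l2^{-l}(4/3)^{2l}<\infty$, it satisfies Theorem~\ref{local}.
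\end{example}

\end{document}
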